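\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}
\def\sE{{\mathcal E}}
\def\sD{{\mathcal D}}
\def\sG{{\mathcal G}}
\def\eps{\varepsilon}
\def\wh{\widehat}
\def\1{{\bf 1}}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Converse of the Mermin--Wagner theorem for XY models with general long-range couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the ferromagnetic XY model on $\Z^2$ with couplings that have the symmetries of the lattice and a finite moment of some positive order, and are otherwise arbitrary. We prove that the model is spontaneously magnetized at low temperature if and only if the random walk with these jump rates is transient. Both properties are equivalent to an integral test for the truncated second moment. No reflection positivity, monotonicity or scaling of the couplings is assumed. For arbitrary summable couplings on $\Z^d$, we prove order under a condition that is sharp on the scale of powers of the logarithm. As an application, we show that spin-wave theory gives the exact first correction to the magnetization.
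\end{abstract}

\tableofcontents

\section{Introduction and main results}

Whether a spin system can break a continuous symmetry is closely tied to the recurrence of a random walk. At low temperature the angles of the spins are expected to behave like a Gaussian field, whose covariance is the Green function of the walk that jumps according to the couplings. This picture predicts order exactly when the walk is transient. One half of the prediction is the Mermin--Wagner theorem. This paper is about the other half.

By a \emph{kernel} we mean an even, summable, nonzero function $J:\Z^d\to[0,\infty)$ with $J(0)=0$. The XY model in a finite set $\Lambda\subset\Z^d$ is the probability measure on angles $(\theta_x)_{x\in\Lambda}$ with density proportional to
\begin{equation}\label{e:model}
\exp\Big(\beta\sum_{\{x,y\}\subset\Lambda}J(x-y)\cos(\theta_x-\theta_y)+h\sum_{x\in\Lambda}\cos\theta_x\Big).
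\end{equation}
Its spontaneous magnetization is $m^*(\beta)=\lim_{h\downarrow0}\lim_{\Lambda\uparrow\Z^d}\langle\cos\theta_0\rangle$. With $d\xi$ the normalized Lebesgue measure on $[-\pi,\pi]^d$, put
\[
\Psi_J(\xi)=\sum_zJ(z)(1-\cos\xi\cdot z),\qquad \sG=\int\frac{d\xi}{\Psi_J(\xi)}.
\]
The walk with jump rates $J$ is transient if and only if $\sG<\infty$. The argument of Mermin and Wagner \cite{MW,Me} gives, for every kernel,
\begin{equation}\label{e:MW}
m^*(\beta)^2\le\frac{\beta}{\sG}\big(1-m^*(\beta)^2\big).
\end{equation}
Thus recurrence excludes order. See \cite{BPK,ISV} for far more general forms of this fact.

In the opposite direction, the infrared bound of \cite{FSS,FILS} gives $m^*(\beta)^2\ge1-2\sG/\beta$, provided that $J$ is reflection positive. This is a rigid condition, which small perturbations of $J$ destroy. By Ginibre's inequality \cite{Gi}, order extends to kernels that dominate a transient reflection positive one. This is enough in dimensions $d\ge3$, where nearest-neighbor couplings already produce order. For $d\le2$, however, transience can be produced by couplings on a very sparse set, and then no such minorant exists (see Section \ref{s:ex}). Other proofs of order use comparison with hierarchical models \cite{KP} or random paths with few intersections \cite{GS}; see also \cite{DM} for random geometric graphs. To our knowledge, none of these methods reaches the transience threshold for general couplings. For recent work on the analogous questions in percolation and in the Ising model, see \cite{HST,WLCY}.

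In this paper we prove the converse of the Mermin--Wagner theorem in the plane. Our starting point is the work of Bae, Kang, Kim and Lee \cite{BKKL} on jump processes with kernel comparable to $|z|^{-d}\psi(|z|)^{-1}$. They showed that the right scale function for such a process is not $\psi$ but
\[
\Phi(r)=\frac{r^2}{2\int_0^r s\,\psi(s)^{-1}ds},
\]
because jumps of all lengths below $r$ contribute to the Poincar\'e inequality at scale $r$ through their second moment. On the lattice, the role of $r^2/\Phi(r)$ is played by
\[
S(r)=\sum_{|z|\le r}J(z)|z|^2.
\]
We call a kernel on $\Z^2$ \emph{square-symmetric} if it is invariant under the eight symmetries of the square. The following is our main result.

\begin{thm}\label{t:main}
Let $J$ be a square-symmetric kernel on $\Z^2$ with $\sum_zJ(z)|z|^\eps<\infty$ for some $\eps>0$. Then the following are equivalent:
\begin{enumerate}
\item[(1)] $m^*(\beta)>0$ for some $\beta<\infty$;
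\item[(2)] the random walk with jump rates $J$ is transient;
\item[(3)] $\displaystyle\int^\infty\frac{dr}{rS(r)}<\infty$.
\end{enumerate}
The implications $(3)\Rightarrow(1)\Rightarrow(2)$ hold without the moment assumption.
\end{thm}

The second theorem needs neither symmetry nor moments, and it includes $d=1$.

\begin{thm}\label{t:general}
Let $J$ be a kernel on $\Z^d$, $d\ge1$. Suppose that for some $p>1$ and $C<\infty$,
\begin{equation}\label{e:level}
\big|\{\xi:\Psi_J(\xi)\le\lambda\}\big|\le\frac{C\lambda}{(\log(1/\lambda))^{p}},\qquad 0<\lambda\le1/2.
\end{equation}
Then $m^*(\beta)>0$ for some $\beta<\infty$.
\end{thm}

Condition \eqref{e:level} holds if the return probability $\int e^{-t\Psi_J}d\xi$ is $O(t^{-1}(\log t)^{-p})$. In particular, it holds whenever the spectral dimension of the walk exceeds two. The theorem is false for $p=1$, as the recurrent kernel $|z|^{-4}$ on $\Z^2$ shows.

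\begin{corollary}\label{c:sw}
Suppose that $J$ satisfies Theorem \ref{t:main}(3) and is square-symmetric, or that it satisfies \eqref{e:level}. Then
\[
m^*(\beta)=1-\frac{\sG}{2\beta}+o(1/\beta)\qquad\text{as }\beta\to\infty.
\]
\end{corollary}

For nearest-neighbor couplings in $d\ge3$, this expansion is contained in \cite{BFLLS}.

\begin{remark}
We do not settle every case. A transient kernel that satisfies neither the assumptions of Theorem \ref{t:main} nor \eqref{e:level} is not covered in general. The proofs rely on Ginibre's method, so they do not apply to spins with three or more components.
\end{remark}

Theorem \ref{t:main} is proved by an induction in which the length scale is squared at each step. We delete the couplings that cross a sparse grid of mirror lines. The remaining model is reflection positive in these lines, and it still satisfies a Poincar\'e inequality of the type proved in \cite[Proposition 3.2]{BKKL}. Each step has three parts.
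\begin{itemize}
\item Reflection positivity carries a rough lower bound on the magnetization to a much weaker external field.
\item Unused couplings with second moment $H$ are switched on. By the Poincar\'e inequality, they restore the previous bound up to an error of order $H^{-1}\log R$, where $R$ is the current scale.
\item The external field is removed.
\end{itemize}
Condition (3) is exactly what makes the errors summable.

Several tools are borrowed. The inequalities in Lemma \ref{l:corr} come from Ginibre's duplicate variables. They are of the kind found by Lebowitz \cite{Le} for the Ising model and in \cite{Du,BFL,MMP} for rotators. Using such inequalities to bound a derivative in the couplings from below goes back to \cite{LP,FP}. Lemma \ref{l:remove} is a quantitative version of the uniqueness argument in \cite{Le,BFL}. Estimate \eqref{e:slide} is the monotonicity behind the sliding-scale infrared bound of \cite{AD}. We prove all of these in the form needed here.

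Section \ref{s:pre} contains the correlation inequalities and two facts about $S$. Theorems \ref{t:main} and \ref{t:general} are proved in Sections \ref{s:plane} and \ref{s:general}. Section \ref{s:app} proves Corollary \ref{c:sw} and recalls the proof of \eqref{e:MW}. Examples are given in Section \ref{s:ex}.

\medskip
\noindent{\it Notations}: We write $|x|$ and $|x|_\infty$ for the Euclidean and maximum norms, $Q_R=\{0,\dots,R-1\}^d$, $a_+=\max\{a,0\}$ and $\wh f(\xi)=\sum_xf(x)e^{i\xi\cdot x}$. The letters $c$ and $C$ denote positive constants that may change from line to line. They may depend on $J$, but never on a scale or on the field.

\section{Preliminary}\label{s:pre}

\subsection{Correlation inequalities}

A \emph{coupling} is a symmetric function $A:\Z^d\times\Z^d\to[0,\infty)$ that vanishes on the diagonal and satisfies $\sup_x\sum_yA(x,y)<\infty$. A kernel $J$ is identified with the coupling $J(x-y)$. Set
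\[
\sE_A(f)=\sum_{\{x,y\}}A(x,y)(f(x)-f(y))^2,\qquad\text{so that}\qquad \sE_J(f)=\int\Psi_J|\wh f|^2d\xi.
\]
The model $(A,h)$, with $h\ge0$, is \eqref{e:model} with $A(x,y)$ in place of $\beta J(x-y)$. For $a\in\Z^\Lambda$ let $\phi(a)=\langle e^{ia\cdot\theta}\rangle=\langle\cos a\cdot\theta\rangle$. Expanding the exponential shows that $\phi\ge0$. We write
\[
m_x=\langle\cos\theta_x\rangle,\qquad G(x,y)=\langle\cos(\theta_x-\theta_y)\rangle,\qquad g(x,y)=G(x,y)-m_xm_y,
\]
and add the superscript $A,h$ when necessary.

\begin{lemma}\label{l:corr}
Let $\Lambda$ be finite and let $o,x,y\in\Lambda$.
\begin{enumerate}
\item[(1)] Let primes refer to a model $(A',h')$ with $A'\le A$ and $h'\le h$. Then $\phi'\le\phi$, and
\[
\big(G(o,y)G'(o,x)-G(o,x)G'(o,y)\big)^2\le2\big(G(x,y)-G'(x,y)\big).
\]
\item[(2)] $\Cov\big(\cos\theta_o,\cos(\theta_x-\theta_y)\big)\ge\frac12\big(g(o,y)m_x-g(o,x)m_y\big)^2$.
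\item[(3)] $g\ge0$, $\ h\sum_yg(x,y)\le2m_x$, and $h\,\partial_hm_x\le m_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take independent samples $\theta,\theta'$ of the two models, and substitute $\theta=\alpha-\gamma$, $\theta'=\alpha+\gamma$. This substitution preserves Haar measure. For $b\in\Z^\Lambda$ and real $s,s'$,
\[
s\cos b\cdot\theta+s'\cos b\cdot\theta'=(s+s')\cos(b\cdot\alpha)\cos(b\cdot\gamma)+(s-s')\sin(b\cdot\alpha)\sin(b\cdot\gamma).
\]
Hence the density of $(\alpha,\gamma)$ is a sum of terms $F(\alpha)F(\gamma)$, with $F$ real and with non-negative coefficients. Consequently $[F_1,F_2]=E\big[F_1(\alpha)\overline{F_2(\gamma)}\big]$ is a positive semidefinite form. Denote its seminorm by $\|\cdot\|$, and let $e_u(\alpha)=e^{iu\cdot\alpha}$. If $u\equiv v$ modulo $2$, then
\[
[e_u,e_v]=\phi\Big(\frac{u+v}2\Big)\phi'\Big(\frac{u-v}2\Big).
\]
In particular $\|e_v\|\le1$.

(1) We have $\|e_b-e_{-b}\|^2=2(\phi(b)-\phi'(b))$, so $\phi'\le\phi$. For $b=\delta_x-\delta_y$ and $v=2\delta_o-\delta_x-\delta_y$,
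\[
[e_b-e_{-b},e_v]=G(o,y)G'(o,x)-G(o,x)G'(o,y).
\]
The claim follows from the Cauchy--Schwarz inequality.

(2) From now on the two models are the same. Then
\begin{equation}\label{e:cov}
\|e_{a+b}-e_{a-b}\|^2=2\Cov(\cos a\cdot\theta,\cos b\cdot\theta).
\end{equation}
For $a=\delta_o$, $b=\delta_x-\delta_y$ and $v=\delta_o-\delta_x-\delta_y$,
\[
[e_{a+b}-e_{a-b},e_v]=G(o,y)m_x-G(o,x)m_y=g(o,y)m_x-g(o,x)m_y.
\]
Apply the Cauchy--Schwarz inequality again.

(3) Write $g=g_L+g_T$, where $g_L(x,y)=\Cov(\cos\theta_x,\cos\theta_y)$ and $g_T(x,y)=\langle\sin\theta_x\sin\theta_y\rangle$. By \eqref{e:cov}, $g_L\ge0$. Moreover,
\begin{align*}
(g_T-g_L)(x,y)&=-\tfrac12E\big[(e^{i\theta'_x}-e^{i\theta_x})(e^{i\theta'_y}-e^{i\theta_y})\big]\\
&=2E\big[\cos(\alpha_x+\alpha_y)\sin\gamma_x\sin\gamma_y\big].
\end{align*}
Expand the density of $(\alpha,\gamma)$. In each term, the $\alpha$-integral is that of a product of cosines. The $\gamma$-integral is that of a polynomial in the variables $\cos\gamma_z,\sin\gamma_z$ with non-negative coefficients. Both integrals are non-negative, so $g_L\le g_T$.

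Integration by parts along a simultaneous rotation of all spins gives $h\sum_yg_T(x,y)=m_x$. Since $\partial_hm_x=\sum_yg_L(x,y)$, the proof is complete.
\end{proof}

By Lemma \ref{l:corr}(1), $\phi(a)$ increases with $\Lambda$. \emph{From now on, $m$, $G$ and $g$ denote the limits as $\Lambda\uparrow\Z^d$.} They have all the symmetries of $A$, and $m$ and $G$ are non-decreasing in $A$ and $h$. For $h>0$ we have $m_x>0$, and Lemma \ref{l:corr}(3) gives
\begin{equation}\label{e:ward}
g\ge0,\qquad\sum_yg(x,y)\le\frac2h,\qquad m_x^{A,h/2}\ge\frac12m_x^{A,h}.
\end{equation}

\begin{lemma}\label{l:der}
Let $A,B$ be couplings and let $h>0$. In the model $(A+tB,h)$, put $f(x)=g(o,x)/m_x$. Then for almost every $t>0$,
\begin{equation}\label{e:der}
\frac d{dt}m_o^2\ge\big(\inf_xm_x\big)^5\,\sE_B(f).
\end{equation}
If $A$ and $B$ are translation invariant, the right side equals $m_o^3\,\sE_B(g(o,\cdot))$.
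\end{lemma}

\begin{proof}
Differentiate in finite volume and use Lemma \ref{l:corr}(2). By Fatou's lemma, for $t_1<t_2$,
\[
m_o(t_2)-m_o(t_1)\ge\frac12\int_{t_1}^{t_2}\sum_{\{x,y\}}B(x,y)\,m_x^2m_y^2\,(f(x)-f(y))^2\,dt.
\]
Lebesgue's differentiation theorem gives \eqref{e:der}.
\end{proof}

We will integrate \eqref{e:der} as follows. If $u$ is non-decreasing on $[0,T]$, then
\begin{equation}\label{e:ode}
u'\ge\frac{(\kappa-u)_+^2}{W}\ \text{ a.e.}\qquad\Longrightarrow\qquad u(T)\ge\kappa-\frac WT.
\end{equation}
Indeed, if $u(T)<\kappa$, then $1/(\kappa-u)$ is positive and non-decreasing, and its derivative is at least $1/W$ almost everywhere.

\subsection{Removing the external field}

The next lemma bounds the effect of a weak field by a function that satisfies the triangle inequality and has a small second moment.

\begin{lemma}\label{l:remove}
Let $A,B$ be couplings invariant under translations by $R\Z^d$. Suppose that $m_x^{A,h}\ge1/4$ for all $x$. Then there is a pseudometric $\rho$ on $\Z^d$, invariant under the same translations, such that
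\[
G^{A+B,0}(x,y)\ge m_x^{A,h}m_y^{A,h}-\rho(x,y)\quad\text{for all }x,y,
\]
and
\[
\sum_{x\in Q_R}\sum_yB(x,y)\rho(x,y)^2\le2^{18}R^dh.
\]
\end{lemma}

\begin{proof}
Let $Z_\Lambda(t,h)$ be the partition function of $(A+tB,h)$ in a cube $\Lambda$. The function $\log\big(Z_\Lambda(t,h)/Z_\Lambda(t,0)\big)$ takes values in $[0,h|\Lambda|]$. Its derivative in $t$ is
\[
\sum_{\{x,y\}\subset\Lambda}B(x,y)\big(G_\Lambda^{A+tB,h}-G_\Lambda^{A+tB,0}\big)(x,y),
\]
and every term is non-negative. Fix a pair $\{x,y\}$. By monotonicity in $\Lambda$, both correlations are uniformly close to their limits on those $R\Z^d$-translates of the pair that lie far from the complement of $\Lambda$. Integrate over $t\in[0,1]$, divide by $|\Lambda|$, and use Fatou's lemma. This gives some $t\in[0,1]$ for which $G=G^{A+tB,h}$ and $G'=G^{A+tB,0}$ satisfy
\[
\sum_{x\in Q_R}\sum_yB(x,y)(G-G')(x,y)\le2R^dh.
\]
Put $q=G'/G\in[0,1]$ and $\rho(x,y)=\sup_o|q(o,x)-q(o,y)|$. Since $g\ge0$, we have $G\ge1/16$. Lemma \ref{l:corr}(1) therefore yields $\rho^2\le2^{17}(G-G')$, which proves the second claim. Since $q(x,x)=1$, we have $1-q\le\rho$. Hence $G^{A+B,0}\ge G'\ge G-\rho$, and the first claim follows from $g\ge0$.
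\end{proof}

\subsection{Basic properties of $S$}

In this subsection $J$ is a square-symmetric kernel on $\Z^2$.

\begin{lemma}\label{l:test}
If $\sum_zJ(z)|z|^\eps<\infty$ and $\sG<\infty$, then condition (3) of Theorem \ref{t:main} holds.
\end{lemma}

\begin{proof}
For every $r$ we have $\Psi_J(\xi)\le|\xi|^2S(r)+Cr^{-\eps}$. Taking $r=|\xi|^{-2/\eps}$ gives $\Psi_J(\xi)\le C|\xi|^2S(|\xi|^{-2/\eps})$ for small $\xi$. Now integrate $1/\Psi_J$ in polar coordinates.
\end{proof}

Let $R_i=2^{2^i}$. The next lemma shares the couplings among these scales.

\begin{lemma}\label{l:share}
Assume condition (3) of Theorem \ref{t:main}. Then there are square-symmetric kernels $K_i$, $i\ge i_1$, with $K_i$ supported in $\{|z|\le R_i^{1/4}\}$, such that
\[
\sum_iK_i\le J\qquad\text{and}\qquad\sum_i\frac{\log R_i}{H_i}<\infty,\quad\text{where }H_i=\sum_zK_i(z)|z|^2.
\]
\end{lemma}

\begin{proof}
Put $S_i=S(R_i^{1/4})$, and choose $i_1$ with $S_{i_1}>0$. Since $S$ is non-decreasing, (3) implies $\sum_{i\ge i_1}2^i/S_i<\infty$. Define $H_i=\frac13\inf_{j\ge i}(2/3)^{j-i}S_j$. Then
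\[
\frac{2^i}{H_i}\le3\sum_{j\ge i}\Big(\frac34\Big)^{j-i}\frac{2^j}{S_j},\qquad \sum_{j=i_1}^iH_j\le\frac{S_i}3\sum_{n\ge0}\Big(\frac23\Big)^n=S_i.
\]
The first inequality shows that $H_i>0$ and $\sum_i2^i/H_i<\infty$. By the second, we can choose the kernels inductively: $K_i$ is a multiple of $J\1_{\{|z|\le R_i^{1/4}\}}-\sum_{j<i}K_j$, by a factor in $(0,1]$, with second moment $H_i$.
\end{proof}

\section{Long-range order in the plane}\label{s:plane}

In this section $J$ is a square-symmetric kernel on $\Z^2$. To prove $(3)\Rightarrow(1)$ in Theorem \ref{t:main}, we may assume that $\sum_zJ(z)\le1$.

We may also assume that the support of $J$ generates $\Z^2$. Indeed, the subgroup it generates is an ideal $w\Z[i]$ of the Gaussian integers, invariant under conjugation. Different cosets do not interact, and $z\mapsto J(wz)$ is again a square-symmetric kernel satisfying (3).

Fix $r_0$ such that the support of $I=J\1_{\{|z|\le r_0\}}$ generates $\Z^2$. Below, $R$ is an integer larger than a constant depending only on $I$.

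\subsection{Couplings cut along mirror lines}

\begin{defn}
The \emph{$R$-mirrors} are the lines on which one of $x_1$, $x_2$, $x_1+x_2$, $x_1-x_2$ equals a given multiple of $R$. A pair $\{x,y\}$ is \emph{cut} if $x$ and $y$ lie strictly on opposite sides of some $R$-mirror. A coupling is \emph{$R$-admissible} if it vanishes on all cut pairs and is invariant under the symmetries of the square and under translations by $R\Z^2$.
\end{defn}

An $R$-admissible coupling is invariant under reflection in every $R$-mirror, and it is also $R^2$-admissible. For a square-symmetric kernel $K$, let $K^R$ be the coupling obtained by setting $K$ to zero on the cut pairs. Then $K^R$ is $R$-admissible.

\begin{lemma}\label{l:path}
Any two nearest neighbors of $\Z^2$ are joined by a path of at most $C$ edges on which $I^R>0$.
\end{lemma}

\begin{proof}
The mirrors divide the plane into closed right isosceles triangles, and a pair contained in one triangle is not cut. Two nearest neighbors are never cut, so they lie in a common triangle $T$.

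Choose $D$ so that any two nearest neighbors are joined by an $I$-path of at most $D$ steps that stays within distance $D$ of them. Call a lattice point of $T$ \emph{deep} if its distance from $\partial T$ is at least $D+2$. Since $T$ is convex, two deep points $x,y$ are joined inside $T$ by an $I$-path of at most $C|x-y|$ steps. It therefore suffices to move any lattice point $x\in T$ to a deep point by a bounded number of steps inside $T$.

Given $r$, if $R$ is large, the ball $B(x,r)$ meets at most two of the lines bounding $T$. Hence $T\supset(x+W)\cap B(x,r)$ for one of the eight closed octants $W$. By symmetry we may take $W=\{0\le z_2\le z_1\}$. Pick $(a,b)\in W$ with $I(a,b)>0$.
\begin{itemize}
\item If $0<b<a$, take $n$ steps $(a,b)$.
\item If $b=0$, take $2n$ steps $(a,0)$ and then $n$ steps $(0,a)$.
\item If $b=a$, take $2n$ steps $(a,a)$ and then $n$ steps $(a,-a)$.
\end{itemize}
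In each case the path stays in $x+W$ and ends at distance at least $n/2$ from its boundary. Take $n=2D+4$, and then $r$ large.
\end{proof}

Let $\sD(f)=\sum_{\{x,y\}:|x-y|=1}(f(x)-f(y))^2$. This form is comparable to $\int|\xi|^2|\wh f|^2d\xi$. Lemma \ref{l:path} gives
\begin{equation}\label{e:DI}
\sD(f)\le C\sE_{I^R}(f).
\end{equation}
Let $\chi$ be the uniform probability on $Q_R$. We will use the elementary bound
\begin{equation}\label{e:chi}
|\wh\chi(\xi)|\le\frac{\pi}{R|\xi|_\infty}.
\end{equation}

\subsection{Functional inequalities}

Let $K\le J$ be a square-symmetric kernel supported in $\{|z|\le R^{1/4}\}$, and set
\begin{equation}\label{e:B}
H=\sum_zK(z)|z|^2\le R^{1/2},\qquad B=K^R+R^{-1/4}I^R.
\end{equation}
The following Poincar\'e inequality says that, above scale $R$, the coupling $B$ acts like a nearest-neighbor coupling of strength $H$, in spite of the cuts.

\begin{prop}\label{p:PI}
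Let $f\in\ell^1(\Z^2)$ and $F(x)=R^{-2}\sum_{y\in x+Q_R}f(y)$. Then $H\sD(F)\le C\sE_B(f)$.
\end{prop}

\begin{proof}
Fix $x$ and $z$ with $|z|\le R^{1/4}$, and write $\nabla_zf(y)=f(y+z)-f(y)$. Each of $y_1$, $y_2$, $y_1\pm y_2$ is equidistributed modulo $R$ on $x+Q_R$. So the proportion of $y\in x+Q_R$ for which $\{y,y+z\}$ is cut is at most $8R^{-3/4}$. By the Cauchy--Schwarz inequality,
\[
(\nabla_zF(x))^2\le\frac2{R^2}\sum_{\substack{y\in x+Q_R\\ \{y,y+z\}\text{ not cut}}}(\nabla_zf(y))^2+\frac{16R^{-3/4}}{R^2}\sum_{y\in x+Q_R}(\nabla_zf(y))^2.
\]
Multiply by $K(z)/2$ and sum over $x$ and $z$. The function $z\mapsto\|\nabla_zf\|_2$ is subadditive, so $\sE_K(f)\le CH\sD(f)$. Using \eqref{e:DI} and \eqref{e:B}, we get
\begin{equation}\label{e:PI1}
\sE_K(F)\le2\sE_{K^R}(f)+CR^{-1/4}\sD(f)\le C\sE_B(f).
\end{equation}
By symmetry, $\sum_zK(z)(\xi\cdot z)^2=H|\xi|^2/2$. Hence $\Psi_K(\xi)\ge cH|\xi|^2$ for $|\xi|\le R^{-1/4}$. For the remaining $\xi$, \eqref{e:chi} gives $H|\wh\chi(\xi)|^2\le C/R$. Since $|\wh F|=|\wh\chi||\wh f|$, it follows that
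\[
H\sD(F)\le C\sE_K(F)+CR^{-1}\sD(f).
\]
Now use \eqref{e:PI1} and \eqref{e:DI}.
\end{proof}

\begin{corollary}\label{c:PI}
For $f\in\ell^1(\Z^2)$, $o\in\Z^2$ and $0<s\le1/2$,
\[
\min_{y\in o+RQ_R}f(y)\le s^2\|f\|_1+C\Big(\frac{\log(1/s)}H\,\sE_B(f)\Big)^{1/2}.
\]
\end{corollary}

\begin{proof}
Split the Fourier inversion formula for $F$ at $|\xi|_\infty=s$, and apply the Cauchy--Schwarz inequality to the outer part. For every $y$, this gives
\[
|F(y)|\le s^2\|f\|_1+C\big(\log(1/s)\sD(F)\big)^{1/2}.
\]
The $R^2$ squares $y+Q_R$, $y\in o+RQ_R$, are disjoint. So the edges of one of them contribute at most $R^{-2}\sD(f)$ to $\sD(f)$. Each point of that square is joined to its corner $y$ by at most $2R$ of these edges. Hence
\[
|F(y)-f(y)|^2\le2R^{-1}\sD(f)\le CH^{-1}\sE_B(f).
\]
Proposition \ref{p:PI} completes the proof.
\end{proof}

\subsection{A preliminary lower bound using reflection positivity}

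\begin{defn}
A coupling $A$ satisfies $\mathrm{Ord}(R,\kappa)$ if it is $R$-admissible and $G^{A,0}(x,y)\ge\kappa$ whenever $|x-y|_\infty\le2R^2$.
\end{defn}

\begin{prop}\label{p:RP}
There is an absolute constant $\eps_0>0$ such that, for all large $R$, condition $\mathrm{Ord}(R,1-\eps_0)$ implies $m_x^{A,h}\ge1/2$ for all $x$, where $h=R^{-14}$.
\end{prop}

\begin{proof}
Work in the model $(A,h)$, and put $w(x)=g(0,2Rx)$. This function has the symmetries of the square, and $\|w\|_1\le2/h$ by \eqref{e:ward}.

Consider a finite volume that is symmetric in an $R$-mirror. Given the spins on the mirror, the configurations on its two sides are independent, and their laws are mirror images. So the measure is reflection positive, and the same holds in the limit. Apply this to linear combinations of the variables $\cos\theta_{2Rx}-m_0$, and separately to those of the variables $\sin\theta_{2Rx}$. We obtain
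\begin{equation}\label{e:RP}
\sum_{x,y}\overline{f(x)}f(y)\,w(y-\vartheta x)\ge0.
\end{equation}
Here $\vartheta$ is the reflection in one of the lines $x_1=0$, $x_1=1/2$, $x_1+x_2=0$, and $f$ has finite support in a closed half-plane bounded by that line.

Recall that if a real sequence $(c_n)_{n\ge0}$ tends to zero and the matrix $(c_{n+n'})$ is positive semidefinite, then $c_n=\int\lambda^n\mu(d\lambda)$ for a finite positive measure $\mu$ on $(-1,1)$. If $(c_{n+n'+1})$ is positive semidefinite as well, then $\mu$ is carried by $[0,1)$. In either case,
\[
\sum_{n\in\Z}c_{|n|}e^{ins}=\int P_\lambda(s)\,\mu(d\lambda),\qquad P_\lambda(s)=\frac{1-\lambda^2}{(1-\lambda)^2+2\lambda(1-\cos s)}.
\]

In \eqref{e:RP}, take $f$ to be a function of the distance to the line, multiplied by a long segment of a plane wave along the line. Divide by the length of the segment and let it tend to infinity. The first two lines show that $c_n=\sum_{x_2}w(n,x_2)e^{i\xi_2x_2}$ has both positivity properties. Therefore $\wh w\ge0$, and for $\xi_1\in[0,\pi]$,
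\begin{equation}\label{e:axis}
\wh w(\xi_1,\xi_2)\text{ is non-increasing and }(1-\cos\xi_1)\wh w(\xi_1,\xi_2)\text{ is non-decreasing in }\xi_1.
\end{equation}
The same holds with the coordinates exchanged. The third line shows that $c_n=\sum_{x_1+x_2=n}w(x)e^{ik(x_1-x_2)}$ has the first property. Thus $\wh w(s+k,s-k)=\int P_\lambda(s)\mu_k(d\lambda)$. For $0\le s\le\pi/2$ and $|\lambda|<1$ we have $P_\lambda(s)\le2P_\lambda(0)$. Taking $s=k$ gives
\begin{equation}\label{e:diag}
\wh w(2k,0)\le2\wh w(k,k),\qquad0\le k\le\pi/2.
\end{equation}
Let $s=|\xi|_\infty$ and $k=|\zeta|_\infty$ satisfy $0<s\le k\le\pi/2$. By \eqref{e:axis} and \eqref{e:diag},
\begin{equation}\label{e:slide}
\wh w(\xi)\le\wh w(s,0)\le\frac{\pi^2k^2}{s^2}\wh w(2k,0)\le\frac{2\pi^2k^2}{s^2}\wh w(k,k)\le\frac{2\pi^2|\zeta|_\infty^2}{|\xi|_\infty^2}\wh w(\zeta).
\end{equation}

By assumption, $w(0)-w(y)=1-G^{A,h}(0,2Ry)\le\eps_0$ for $|y|_\infty\le R$. Averaging over differences of two points of $Q_R$ gives $\int(1-|\wh\chi|^2)\wh w\,d\zeta\le\eps_0$. By \eqref{e:chi},
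\[
\int_{|\zeta|_\infty\ge2\pi/R}\wh w(\zeta)\,d\zeta\le2\eps_0.
\]
Divide \eqref{e:slide} by $|\zeta|_\infty^2$ and integrate over $2\pi/R\le|\zeta|_\infty\le\pi/2$. The result is
\[
\wh w(\xi)\le\frac{C\eps_0}{|\xi|^2_\infty\log R}\qquad\text{for }0<|\xi|_\infty\le2\pi/R.
\]
For $|\xi|_\infty\le h$ we use $\wh w\le2/h$ instead. Since $\log(1/h)=14\log R$,
\[
1-m_0^2=\int\wh w\,d\xi\le C\eps_0+2h,
\]
with an absolute constant $C$.

Finally, given $x$, choose $v\in2R\Z^2$ with $|x-v|_\infty\le R$. The inequality
\[
1-\cos\theta_x\le2(1-\cos(\theta_x-\theta_v))+2(1-\cos\theta_v)
\]
gives $1-m_x\le2\eps_0+2(1-m_0)$. This is at most $1/2$ if $\eps_0$ is small and $R$ is large.
\end{proof}

\subsection{Consequences of the Poincar\'e inequality and Proposition \ref{p:RP}}

Proposition \ref{p:RP} multiplies the deficit $1-\kappa$ by a constant, so it cannot be iterated by itself. The Poincar\'e inequality turns this loss into a small additive one.

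\begin{prop}\label{p:step}
Let $K$ and $H$ be as in \eqref{e:B}. Suppose that $A$ satisfies $\mathrm{Ord}(R,\kappa)$ with $\kappa\ge1-\eps_0$. Then $A+K^R+2R^{-1/4}I^R$ satisfies $\mathrm{Ord}(R^2,\kappa')$, where
\[
\kappa'=\kappa-C_1\Big(\frac{\log R}H+\frac1R\Big)
\]
and $C_1$ depends only on $I$.
\end{prop}

\begin{proof}
Let $h=R^{-14}$, let $B$ be as in \eqref{e:B}, and consider the models $(A+tB,h)$, $0\le t\le1$. By Proposition \ref{p:RP} and monotonicity, $m_x\ge1/2$ for all $x$ and $t$.

Fix $o\in\Z^2$ and let $f(x)=g(o,x)/m_x$. By \eqref{e:ward}, $f\ge0$ and $\|f\|_1\le4/h$. For $y\in o+RQ_R$ we have $m_y=m_o$ by periodicity, and $G(o,y)\ge\kappa$. Hence $f(y)\ge\kappa-m_o^2$ at these points. Corollary \ref{c:PI} with $s=h$ and Lemma \ref{l:der} give, for almost every $t$,
\[
(\kappa-4h-m_o^2)_+^2\le\frac{C\log R}H\,\sE_B(f)\le\frac{C\log R}H\,\frac d{dt}m_o^2.
\]
By \eqref{e:ode},
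\begin{equation}\label{e:restore}
\big(m_o^{A+B,h}\big)^2\ge\kappa-4h-\frac{C\log R}H\qquad\text{for every }o\in\Z^2.
\end{equation}

Now apply Lemma \ref{l:remove} to the couplings $A+B$ and $R^{-1/4}I^R$. On every edge where $I^R>0$, the resulting pseudometric satisfies $\rho^2\le CR^{9/4}h$. By Lemma \ref{l:path} and the triangle inequality, for $|x-y|_\infty\le2R^4$,
\[
\rho(x,y)\le CR^4R^{9/8}R^{-7}\le C/R.
\]
Together with \eqref{e:restore}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The implication $(1)\Rightarrow(2)$ follows from \eqref{e:MW}, and $(2)\Rightarrow(3)$ is Lemma \ref{l:test}.

Assume (3), and take $K_i$ and $H_i$ from Lemma \ref{l:share}. Choose $i_0\ge i_1$ so large that the results of this section apply to all $R\ge R_{i_0}$, and
\[
C_1\sum_{i\ge i_0}\Big(\frac{\log R_i}{H_i}+\frac1{R_i}\Big)\le\frac{\eps_0}2.
\]
Let $A_{i_0}=\lambda I^{R_{i_0}}$. By Lemma \ref{l:path}, any $x,y$ with $|x-y|_\infty\le2R_{i_0}^2$ are joined by a self-avoiding path of at most $CR_{i_0}^2$ edges of this coupling. Deleting all other edges can only decrease $G(x,y)$, and the correlation along the path tends to $1$ as $\lambda\to\infty$. So $A_{i_0}$ satisfies $\mathrm{Ord}(R_{i_0},1-\eps_0/2)$ for large $\lambda$.

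Define $A_{i+1}=A_i+K_i^{R_i}+2R_i^{-1/4}I^{R_i}$. Since $R_{i+1}=R_i^2$, Proposition \ref{p:step} shows by induction that every $A_i$ satisfies $\mathrm{Ord}(R_i,1-\eps_0)$. Moreover, $A_i\le\beta J$ for all $i$, where
\[
\beta=\lambda+1+2\sum_iR_i^{-1/4}<\infty.
\]
By Proposition \ref{p:RP} and monotonicity, $m_0^{\beta J,h}\ge1/2$ for $h=R_i^{-14}$ and every $i\ge i_0$. Hence $m^*(\beta)\ge1/2$.
\end{proof}

\section{Long-range order for general couplings}\label{s:general}

In this section $J$ satisfies \eqref{e:level}, and we may assume that $1<p\le2$. Reflection positivity is no longer available. We replace Proposition \ref{p:RP} by a slower argument that halves the field one step at a time.

\subsection{Functional inequalities}

The proof of part (2) below is Carron's volume argument \cite{Ca}.

\begin{lemma}\label{l:FK}
\begin{enumerate}
\item[(1)] Let $f\ge0$ be summable, and let $f_j$ be its $2^j$-th largest value, counted with multiplicity. Then for $1\le i<j$,
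\[
(f_i-f_j)^2\le C(j-i)\,i^{-p}\,\sE_J(f).
\]
\item[(2)] Let $\ell\ge0$ be even and subadditive on $\Z^d$, with $\ell(0)=0$ and $\sum_zJ(z)\ell(z)^2\le1$. Then $V(r)=\#\{z:\ell(z)<r\}$ satisfies
\[
V(r)\ge cr^2(\log(2+r))^p\qquad\text{for all }r>0,
\]
with $c$ independent of $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $F$ is supported on at most $v$ points, then $|\wh F|^2\le v\|F\|_2^2$. For $\lambda=c(\log(1+v))^p/v$ with $c$ small, \eqref{e:level} gives $|\{\Psi_J\le\lambda\}|\le1/(2v)$. Plancherel's identity then yields
\begin{equation}\label{e:FK}
\sE_J(F)\ge\frac{c(\log(1+v))^p}v\,\|F\|_2^2.
\end{equation}

(1) The function $F_n=(\min\{f,f_n\}-f_{n+1})_+$ is supported on fewer than $2^{n+1}$ points, and it equals $f_n-f_{n+1}$ on at least $2^n$ points. By \eqref{e:FK},
\[
\sE_J(F_n)\ge cn^p(f_n-f_{n+1})^2.
\]
These are truncations of $f$ at disjoint ranges of levels, so $\sum_n\sE_J(F_n)\le\sE_J(f)$. Sum over $i\le n<j$ and use the Cauchy--Schwarz inequality.

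(2) Suppose that $V(2r)<\infty$, and let $F=(2r-\ell)_+$. By subadditivity, $|F(x+z)-F(x)|\le\ell(z)$, so $\sE_J(F)\le V(2r)$. Also $\|F\|_2^2\ge r^2V(r)$. Thus \eqref{e:FK} gives
\begin{equation}\label{e:vol}
V(2r)^2\ge cr^2V(r)\big(\log(1+V(2r))\big)^p.
\end{equation}
Note that $V\ge1$. If $c_1$ is small, the bound $V(r)\ge c_1r^2$ holds for $r\le1$, and \eqref{e:vol} carries it from $r$ to $2r$. So it holds for all $r$, and consequently
\[
\log(1+V(2r))\ge c\log(2+2r).
\]
Insert this in \eqref{e:vol}. The same induction now proves $V(r)\ge c_2r^2(\log(2+r))^p$ for small $c_2$.
\end{proof}

\subsection{Passing to weaker fields}

Write $u(\beta,k)=\big(m_0^{\beta J,\,2^{-k}}\big)^2$. This is non-decreasing in $\beta$ and non-increasing in $k$. By \eqref{e:ward},
\begin{equation}\label{e:half}
u(\beta,k+1)\ge u(\beta,k)/4.
\end{equation}

\begin{prop}\label{p:gen}
There are $k_0$ and $C_2$ with the following property. Let $k_0\le k\le l$ be integers, let $k^{-2}\le\eta\le1/2$, and suppose that $u(\beta,l)\ge1/16$. Then
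\[
u(\beta+\delta,l)\ge u(\beta,k)-\eta\qquad\text{whenever}\qquad\delta\ge C_2\,\frac{l-k+\log(1/\eta)}{\eta\,k^p}.
\]
\end{prop}

\begin{proof}
Put $\kappa=u(\beta,k)$ and $W=k^{-p}(l-k+\log(1/\eta))$. Apply Lemma \ref{l:remove} with $R=1$, $A=\beta J$, $B=k^{-p}J$ and $h=2^{-k}$. The function $z\mapsto\rho(0,z)$ is even and subadditive, and
\[
\sum_zJ(z)\rho(0,z)^2\le Ck^p2^{-k}.
\]
Normalize it and apply Lemma \ref{l:FK}(2) with $r=c\eta2^{k/2}k^{-p/2}$. Since $\log r\ge ck$ for large $k$, there are at least $c\eta^22^k$ points $z$ with $\rho(0,z)<\eta/3$. At these points,
\[
G^{tJ,0}(0,z)\ge\kappa-\eta/3\qquad\text{for all }t\ge\beta+k^{-p}.
\]

For such $t$, let $f=g(0,\cdot)$ in the model $(tJ,2^{-l})$. Set
\[
i=\lfloor\log_2(c\eta^22^k)\rfloor,\qquad j=l+\lceil\log_2(6/\eta)\rceil.
\]
We may take $c\le1$, so that $k/2\le i<j$ for large $k$. We have $f_i\ge\kappa-\eta/3-u(t,l)$, while \eqref{e:ward} gives $f_j\le2^{l+1-j}\le\eta/3$. By Lemma \ref{l:FK}(1) and Lemma \ref{l:der}, for almost every such $t$,
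\[
\big(\kappa-2\eta/3-u(t,l)\big)_+^2\le CW\sE_J(f)\le CW\,\partial_tu(t,l).
\]
Hence \eqref{e:ode} gives $u(\beta+\delta,l)\ge\kappa-2\eta/3-CW/(\delta-k^{-p})$. The last term is at most $\eta/3$ if $C_2$ is large.
\end{proof}

\begin{lemma}\label{l:stairs}
There is $C_3$ such that the following holds for all large $k$, with $s=C_3k^{-p}\log k$. If $u(\beta,k)\ge3/4$, then
\[
u(\beta+ns,k+n)\ge1/2\qquad\text{for }n=0,1,\dots,k.
\]
\end{lemma}

\begin{proof}
We use induction on $n$. Let $n\ge1$, and assume the claim for all smaller values. Define
\[
n_0=0,\qquad n_{j+1}=n-\lfloor(n-n_j)/2\rfloor,
\]
up to the first index $q$ with $n_q=n$. Put $n_{q+1}=n+1$ and $d_j=n_{j+1}-n_j\ge1$. The distance to $n$ is halved at each step, so
\[
q\le1+\log_2k,\qquad d_{j-1}\le3d_j\quad(1\le j\le q),\qquad\sum_{j=1}^qd_j^{-1/2}\le C.
\]
Let $\eta_j=c_0(d_j^{-1/2}+1/\log k)$, with an absolute constant $c_0$ so small that $\sum_{j=1}^q\eta_j\le1/4$.

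Put $t_j=\beta+(n_j-1)s$. For $1\le j\le q$, the induction hypothesis at $n_j-1$ and \eqref{e:half} give $u(t_j,k+n_j)\ge1/8$. Since $\log(1/\eta_j)\le Cd_j$ and $1/\eta_j\le C\log k$, a large $C_3$ ensures that
\[
t_{j+1}-t_j=d_js\ge C_2\,\frac{d_{j-1}+\log(1/\eta_j)}{\eta_j\,k^p}.
\]
Proposition \ref{p:gen} therefore gives
\[
u(t_{j+1},k+n_j)\ge u(t_j,k+n_{j-1})-\eta_j,\qquad1\le j\le q.
\]
Summing over $j$, we obtain $u(\beta+ns,k+n)\ge u(\beta,k)-1/4\ge1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}]
Let $\sigma=(p-1)/2$, and suppose that $k$ is large and $u(\beta,k)\ge3/4$. Lemma \ref{l:stairs} gives $u(\beta+C_3k^{1-p}\log k,2k)\ge1/2$. We can then apply Proposition \ref{p:gen} with $l=2k$ and $\eta=k^{-\sigma}$, which yields
\begin{equation}\label{e:iter}
u(\beta+Ck^{-\sigma},2k)\ge u(\beta,k)-k^{-\sigma}.
\end{equation}

Fix a large $k$ with $\sum_{i\ge0}(2^ik)^{-\sigma}\le1/8$. There is $\beta_0$ with $u(\beta_0,k)\ge7/8$. To see this, pick $z$ with $J(z)>0$ and restrict the model to $\{0,z,\dots,(N-1)z\}$. As $\beta\to\infty$, these spins act as a single spin in the field $N2^{-k}$, and $N$ can be taken as large as we like.

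Iterating \eqref{e:iter} gives $u(\beta_0+C,2^ik)\ge3/4$ for all $i$. Thus $m^*(\beta_0+C)>0$.
\end{proof}

\section{Application to the spin-wave expansion}\label{s:app}

We first recall Mermin's proof of \eqref{e:MW}. Write the density \eqref{e:model} as $e^{-U}$. Let $f$ be finitely supported with $f(0)=1$, and put $D=\sum_xf(x)\partial_{\theta_x}$. In a large finite volume, integration by parts gives
\[
m_0=\langle\sin\theta_0\,DU\rangle,\qquad\langle(DU)^2\rangle=\langle D^2U\rangle\le\beta\sE_J(f)+h\|f\|_2^2.
\]
Since $\langle\sin^2\theta_0\rangle\le1-m_0^2$, the Cauchy--Schwarz inequality yields in the limit
\[
m^*(\beta)^2\le\beta\sE_J(f)\big(1-m^*(\beta)^2\big).
\]
By the Dirichlet principle, the infimum of $\sE_J(f)$ over such $f$ is $1/\sG$. This proves \eqref{e:MW}.

\begin{proof}[Proof of Corollary \ref{c:sw}]
By Theorem \ref{t:main} or \ref{t:general}, $m^*(\beta_1)>0$ for all large $\beta_1$, and so $\sG<\infty$. In the model $(tJ,h)$, with $t\ge\beta_1$ and $h>0$, let $f=g(0,\cdot)$. Then
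\[
(1-m_0^2)^2=\Big(\int\wh f\,d\xi\Big)^2\le\sG\,\sE_J(f).
\]
Apply Lemma \ref{l:der} and \eqref{e:ode}, and let $h\downarrow0$. Together with \eqref{e:MW}, this gives
\[
\frac{\sG\,m^*(\beta)^2}\beta\le1-m^*(\beta)^2\le\frac{\sG}{m^*(\beta_1)^3(\beta-\beta_1)},\qquad\beta>\beta_1.
\]
In particular $m^*(\beta)\to1$. Multiply by $\beta$, let $\beta\to\infty$, and then let $\beta_1\to\infty$. We obtain $\beta(1-m^*(\beta)^2)\to\sG$, which is the claim.
\end{proof}

\section{Examples}\label{s:ex}

\begin{example}
On $\Z^2$, let $J(z)=k^s4^{-k}$ for $z=(\pm2^k,0)$ and $z=(0,\pm2^k)$, $k\ge1$. Let $J=1$ on nearest neighbors and $J=0$ elsewhere. Then $S(2^k)$ is comparable to $\sum_{j\le k}j^s$. By Theorem \ref{t:main}, the model orders at low temperature if and only if $s>0$.

This cannot be obtained by comparison with a reflection positive kernel $J'\le J$. For such a kernel, the matrix $J'(x_1+y_1-1,x_2-y_2)$, indexed by points with $x_1,y_1\ge1$, is positive semidefinite. Its diagonal vanishes for $x_1\ge2$, so $J'(z)=0$ for $|z_1|\ge2$. The same holds for the second coordinate. Hence $J'$ has finite range and is recurrent.
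\end{example}

\begin{example}
The gaps can be arbitrarily long. Let $z_k\in\Z^2$ satisfy $3^k\le|z_k|<|z_{k+1}|$. Put $J=2^k|z_k|^{-2}$ on the orbit of $z_k$ under the symmetries of the square, and $J=0$ elsewhere. This kernel has a finite first moment, and $S(r)$ is comparable to $2^k$ for $|z_k|\le r<|z_{k+1}|$. So the model orders at low temperature if and only if
\[
\sum_k2^{-k}\log|z_k|<\infty.
\]
\end{example}

\begin{example}
On $\Z$, let $J(\pm2^k)=2^{-sk}$ for $k\ge0$, where $s>0$, and let $J=0$ elsewhere. Choosing $k$ with $2^k|\xi|\in[\pi/2,\pi]$ shows that $\Psi_J(\xi)\ge c|\xi|^s$. For $s<1$, Theorem \ref{t:general} gives order at low temperature. For $s\ge1$ we have $\Psi_J(\xi)\le C|\xi|$, so $m^*(\beta)=0$ for all $\beta$ by \eqref{e:MW}.
\end{example}

\end{document}
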